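# FINITE TIME BLOW-UP FOR THE SINE-GORDON EQUATION IN HIGH DIMENSIONS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper concerns the smoothness of real-valued solutions of the scalar Cauchy problem

$$
\begin{aligned}
\partial_t^2u-\Delta u+g(u)&=0 &&\text{in }\mathbb R\times\mathbb R^n,\\
u=\lambda\varphi,\quad \partial_tu&=0&&\text{for }t=0 .
\end{aligned}\tag{1.1}
$$

Here $g\in C_b^\infty(\mathbb R)$, meaning that $g$ and all its derivatives are bounded, and $g(0)=0$. The function $\varphi\in C_0^\infty(\mathbb R^n)$ is radial and not identically zero, and $\lambda>0$. The main example is the sine-Gordon equation, $g(u)=\sin u$.

Since $g$ is Lipschitz, (1.1) has a global solution with values in $H^2$. The question is whether this solution stays smooth. It does for $n\le9$. In high dimensions the question has, to our knowledge, been open for the sine-Gordon equation, and no scalar counterexample of any kind was known. We show that the answer is negative.

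A related threshold appears in work of Johnsen and Runst [JR]. They weighed the smoothness lost under $u\mapsto g(u)$ against that gained by solving a linear elliptic problem. They found a region of function spaces, bounded by a hyperbola, where the loss prevails and which a bootstrap argument has to avoid. This region meets the $H^s$ scale precisely when $n\ge12$. The weight used below corresponds to a point inside the region, and we show that for the wave equation the weighted supremum of $u$ doubles infinitely often in finite time.

**Review.** There are two results, and one estimate common to both.

(i) (Theorem 2.1.) In all sufficiently high dimensions, the solution of the sine-Gordon equation becomes unbounded in finite time, for every $\varphi$ and all large $\lambda$.

(ii) (Theorem 2.2.) For each $n\ge12$, every admissible non-linearity has arbitrarily small perturbations in $C_b^\infty$ for which blow-up occurs.

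(iii) (Proposition 3.3.) As long as the weighted supremum does not double, the integrals of $g(u)$ along incoming light rays have almost no high frequencies. Both theorems follow by finding a ray where this fails.

**Example 1.1.** Apply (ii) to the zero non-linearity. For $n=12$ this gives a blow-up solution of (1.1) with $|g^{(k)}|\le1$ for all $k\geq 0$. Like the sine, this $g$ is an entire function of exponential type.

**Other works.** Global regularity for $n\le9$ goes back to Heinz, Pecher, Brenner and von Wahl; see [BW] and the appendix of [T]. The closest earlier result is due to Tao [T], who constructed blow-up for $n\ge11$ for *systems* of two equations with a specially built, non-Hamiltonian non-linearity. He points out that his method reaches neither scalar equations nor the sine-Gordon equation, and he leaves the construction of a Hamiltonian example open. Scalar equations are automatically Hamiltonian.

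The underlying picture is Tao's: a large wave makes $g(u)$ oscillate rapidly, and the resulting wave focuses to a still larger one. His proof prescribes the solution and reads off the non-linearity, which is impossible when $g$ is given. We use rescaling at a maximum point and Liouville theorems, a method familiar from elliptic and parabolic problems [PQS]. Lemma 3.2 is a quantitative version of the propagation of striated regularity of Rauch and Reed [RR].

Blow-up for real-valued defocusing equations with supercritical *power* non-linearities was recently obtained in [CIP, SWZ]. Those results do not cover bounded $g$.

**Contents.** 2. Main results and notation, 3. Estimates along incoming rays, 4. The sine-Gordon equation, 5. Dimensions twelve and higher, 6. Final remarks.

## 2. Main Results and Notation

We use the following standard consequences of the energy method; cf. [So] and [T, §1].

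- Problem (1.1) has a unique maximal smooth solution $u_g$, defined for $|t|<T_{\max}$. It is radial and even in $t$, and its support spreads with speed at most one.
- If $T_{\max}<\infty$, then $u_g$ is unbounded.
- If $T<T_{\max}$ and $g_j\to g$ in $C_b^\infty$ with $g_j(0)=0$, then $u_{g_j}\to u_g$ uniformly for $|t|\le T$. This follows from Gronwall's inequality in $H^k$, $k>n/2$.

**Theorem 2.1.** *There is an integer $n_0$ with the following property. Let $n\ge n_0$ and $g=\sin$, and let $\varphi\in C_0^\infty(\mathbb R^n)$ be radial and non-zero. Then there are $\bar T,\lambda_0<\infty$ such that $T_{\max}\le\bar T$ for every $\lambda\ge\lambda_0$. In particular, (1.1) then has no global classical solution.*

For the second result let

$$\mathcal H=\{h\in C^\infty(\mathbb R;\mathbb R): h(0)=0,\ |h^{(k)}|\le1\text{ for all }k\ge0\}.$$

**Theorem 2.2.** *Let $n\ge12$, and let $\varphi\in C_0^\infty(\mathbb R^n)$ be radial and non-zero. There is $\bar T<\infty$ with the following property. Given $\eta>0$ and $g_0\in C_b^\infty(\mathbb R)$ with $g_0(0)=0$, for every sufficiently large $\lambda$ there is $g\in g_0+\eta\mathcal H$ for which $T_{\max}\le\bar T$.*

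The number $12$ comes from the following count, which is only motivation. Suppose $|u|\lesssim|x|^{-\alpha}$, as for a radial function in $H^s$ with $s=\frac n2-\alpha$, and suppose the amplitude $A$ is reached at radius $A^{-1/\alpha}$. After rescaling, a stationary point of $u$ on an incoming ray emits a signal of frequency $A$ and strength $A^{-2/\alpha-1/2}$. The assumed bound leaves room only for the strength $A^{\alpha-(n-5)/2}$. The two are incompatible when

$$\alpha^2-(\tfrac n2-3)\alpha+2<0,\quad\text{that is,}\quad s^2-(\tfrac n2+3)s+\tfrac{3n}2+2<0. \tag{2.1}$$

This is the interior of the hyperbola in [JR, Theorem 2.1] for $p=2$, which rests on composition estimates of Sickel [Si]. It is non-empty exactly when $\frac n2>3+\sqrt8$.

### 2.1. Notation

Put $r=|x|$, $\kappa=\frac{n-1}2$, $\Box=\partial_t^2-\Delta$, $D_\pm=\partial_t\pm\partial_r$ and $\mathcal D_T=\{|t|+r\le T\}$. Radial functions are regarded as functions of $(t,r)$, and $\partial^\gamma$ refers to these variables. For radial $f$,

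$$D_+D_-f=\Box f+\tfrac{2\kappa}r\partial_rf,\qquad D_+D_-(r^\kappa f)=r^\kappa\Box f-\kappa(\kappa-1)r^{\kappa-2}f, \tag{2.2}$$

$$D_\mp(r^\kappa D_\pm f)=r^\kappa\Box f\mp\kappa r^{\kappa-1}D_\mp f. \tag{2.3}$$

For $\xi>0$, *the ray $\xi$* is $\{(\xi-r,r):0<r\le\xi\}$, and

$$\int_\xi f=\int_0^\xi f(\xi-r,r)\,dr .$$

For functions on a ray, a prime means $d/dr=-D_-$.

We write $\langle y\rangle=1+|y|$ and fix $\chi\in C_0^\infty(]-2,2[)$ with $\chi=1$ on $[-1,1]$. The letter $C_0$ denotes absolute constants, in particular independent of $n$. Constants $C$, and those in $O$-terms, may depend on $n,\varphi,g_0,\eta$ and other fixed parameters. They never depend on $\lambda$ or on the quantities $g,T,\Lambda,t_0,r_0$ below.

### 2.2. Reduction to a growth property

The two theorems correspond to the following choices:

- (I) $n\ge n_0\geq17$, $\ \alpha=\kappa/4$, $\ L=1$, $\ \mathcal G=\{\sin\}$;
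- (II) $n\ge12$, $\ \alpha=3/2$, $\ L=L(n)$ as in Lemma 5.1, $\ \mathcal G=g_0+\eta\mathcal H$.

In both cases

$$\alpha\ge\tfrac32,\qquad\kappa\ge2\alpha+\tfrac52. \tag{2.4}$$

Let $\varphi$ be supported in $r\le T_0$ and put $c_\varphi=\max r^\alpha|\varphi|$. By the Cauchy–Schwarz inequality there is $C_\varphi$ such that $|f|\le C_\varphi r^{1/2-\kappa}$ for all radial $f\in C_0^\infty$ with $\|\nabla f\|_2\le2\|\nabla\varphi\|_2$. Define

$$\rho_j=(2^{-j}C_\varphi/c_\varphi)^{1/(\kappa-\alpha-1/2)},\qquad \bar T=T_0+L\sum_{j\ge0}\rho_j .$$

From now on $\lambda$ is large, and we assume for contradiction that

$$T_{\max}>\bar T\quad\text{for every }g\in\mathcal G. \tag{2.5}$$

For $T_0\le T\le\bar T$ set $\Lambda(g,T)=\max_{\mathcal D_T}r^\alpha|u_g|$, so that $\Lambda(g,T)\ge c_\varphi\lambda$.

**Proposition 2.3.** *The following holds for all sufficiently large $\lambda$. Let $g\in\mathcal G$, and let the maximum $\Lambda=\Lambda(g,T)$ be attained at $(t_0,r_0)$ with $t_0\ge0$. Put $A=\Lambda r_0^{-\alpha}$ and suppose that $T':=T+Lr_0\le\bar T$.*

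*In case* (I), $\Lambda(g,T')>2\Lambda$.

*In case* (II), *if $g+A^{-1/20}\mathcal H\subset\mathcal G$, then $\Lambda(\tilde g,T')>2\Lambda$ for some $\tilde g\in g+A^{-1/20}\mathcal H$.*

*Proof of Theorems 2.1 and 2.2.* The functions $g(u_g)$ are uniformly bounded and supported in a fixed ball for $|t|\le\bar T$. The energy inequality therefore gives

$$\|\nabla u_g(t)\|_2\le\lambda\|\nabla\varphi\|_2+C\le2\lambda\|\nabla\varphi\|_2 .$$

Hence $|u_g|\le C_\varphi\lambda r^{1/2-\kappa}$. Consequently $\Lambda\ge2^jc_\varphi\lambda$ implies

$$r_0\le\rho_j,\qquad A^{-1/20}\le\delta_j:=(2^jc_\varphi\lambda\bar T^{-\alpha})^{-1/20}.$$

In case (II) take $\lambda$ so large that $\sum\delta_j\le\eta$.

Start from $T_0$ and $g_0$, where $g_0=\sin$ in case (I). The proposition yields inductively $g_j\in\mathcal G$ and $T_j\le T_0+L\sum_{i<j}\rho_i$ with

$$\Lambda(g_j,T_j)\ge2^jc_\varphi\lambda,\qquad g_{j+1}-g_j\in\delta_j\mathcal H .$$

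The $g_j$ converge in $C_b^\infty$ to an element of $\mathcal G$. By (2.5), the $u_{g_j}$ are then uniformly bounded on $\mathcal D_{\bar T}$. This contradicts $\Lambda(g_j,T_j)\to\infty$. ∎

It remains to prove Proposition 2.3.

## 3. Estimates along Incoming Rays

Let $\Lambda,t_0,r_0,T',A$ be as in Proposition 2.3. In this section $u$ is the solution for *any* non-linearity in $\mathcal G$, again denoted by $g$, such that $r^\alpha|u|\le2\Lambda$ on $\mathcal D_{T'}$.

We replace $u$ by $u(r_0t,r_0x)$ and $t_0$ by $t_0/r_0$. With $\varepsilon=r_0^2$ and $S=T'/r_0\ge t_0+1+L$, we then have

$$\Box u=-\varepsilon g(u),\qquad|u|\le2Ar^{-\alpha}\quad\text{in }\mathcal D_S. \tag{3.1}$$

Since $\Lambda\ge c_\varphi\lambda\ge1$ and $\alpha\ge\frac32$,

$$A\ge AS^{-\alpha}\ge\lambda/C,\qquad\varepsilon S^2\le C,\qquad\varepsilon\ge A^{-4/3},\qquad S\le CA. \tag{3.2}$$

In particular $A$ is large when $\lambda$ is.

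### 3.1. Splitting off a free wave

By a *profile* we mean a smooth radial solution $V$ of $\Box V=0$ in some $\mathcal D_S$ which is even in $t$ and satisfies $|V|\le3r^{-\alpha}$.

**Lemma 3.1.** *One has $u=AV+w$ in $\mathcal D_S$, where $V$ is a profile and*

$$|D_\pm w|\le C\varepsilon r,\qquad|w|\le C\varepsilon r^2\le C. \tag{3.3}$$

*Moreover, every profile satisfies*

$$|\partial^\gamma V|\le C_0\,\kappa^{|\gamma|}r^{-\alpha-|\gamma|}\qquad(|\gamma|\le3). \tag{3.4}$$

*Proof.* Let $AV(t,x)$ be the mean of $u(t+x\cdot e,0)$ over unit vectors $e$. This is a radial free wave, even in $t$. The function $w=u-AV$ vanishes together with its gradient on the axis $r=0$. Hence $M=\sup_{\mathcal D_S}r^{-1}\max_\pm|D_\pm w|$ is finite.

Both characteristics from a point of $\mathcal D_S$ to the axis stay in $\mathcal D_S$. Integrating (2.3) along them gives

$$M\le\frac{\kappa M+\varepsilon\|g\|_\infty}{\kappa+1}.$$

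Thus $M\le\varepsilon\|g\|_\infty$, which proves (3.3). The bound $|V|\le3r^{-\alpha}$ follows from (3.1) and (3.2).

Next let $f$ be a smooth radial free wave with $|f|\le Br^{-\beta}$, where $\beta\le\alpha+2$. Integrating the second identity in (2.2) from the axis and using (2.4), we get

$$|D_\pm(r^\kappa f)|\le\frac{\kappa(\kappa-1)}{\kappa-1-\beta}Br^{\kappa-1-\beta}\le5\kappa Br^{\kappa-1-\beta}.$$

So $|\partial_tf|,|\partial_rf|\le6\kappa Br^{-\beta-1}$. Apply this to $V$, $\partial_tV$ and $\partial_t^2V$. The remaining derivatives are obtained from $V_{rr}=V_{tt}-2\kappa V_r/r$. ∎

For a profile we put

$$z=\kappa^{-1}\partial_tV,\qquad q=-\kappa^{-1}D_-V .$$

Thus $V'=\kappa q$ along rays, and $z=0$ for $t=0$. By (2.2),

$$D_+q=-\frac{2\kappa}r(z+q). \tag{3.5}$$

### 3.2. Derivatives across the rays

Let $\mu(r)=Ar^{-\alpha-1}$. By (3.2), $1/r\le\mu$ in $\mathcal D_S$.

Before rescaling, the equation gives $|\partial^\gamma u|\le C_\gamma\lambda^{|\gamma|}$ at $t=0$ for $|\gamma|\ge1$. Since $\lambda r_0\le C\mu$ for $r\le S$, the rescaled solution satisfies

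$$|\partial^\gamma u(0,r)|\le C_\gamma\,\mu(r)^{|\gamma|}\qquad(|\gamma|\ge1,\ 0<r\le S). \tag{3.6}$$

We also write

$$v=r^\kappa u,\qquad G=D_-D_+v=-\varepsilon r^\kappa g(u)-\kappa(\kappa-1)r^{\kappa-2}u. \tag{3.7}$$

**Lemma 3.2.** *In $\mathcal D_S\cap\{t\ge0\}$ one has, for every $j\ge1$,*

$$|D_+^ju|\le C_j\mu^j,\qquad|D_+^jG|\le C_jr^{\kappa-2}\mu^j .$$

*Proof.* Lemma 3.1 gives $|D_+u|\le C\mu$. Fix $k\ge n$, and let $X$ be the least number $\ge2$ such that $|D_+^ku|\le X^{k-1}\mu^k$ in the region. It is finite because $u$ is smooth. We claim that

$$|D_+^ju|\le CX^{j-1}\mu^j\qquad(1\le j\le k). \tag{3.8}$$

Given $(t,r)$, let $d=(X\mu(r))^{-1}\le r/2$. Consider the segment $(t-\sigma,r-\sigma)$, $0\le\sigma\le\min(t,d)$, on which $\mu\le C\mu(r)$. If $t\ge d$, apply to $f=D_+u$ the interpolation inequality

$$|f^{(j-1)}|\le C\bigl(d^{1-j}\sup|f|+d^{k-j}\sup|f^{(k-1)}|\bigr)$$

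for an interval of length $d$. If $t<d$, use Taylor's formula from the endpoint at time $0$, together with (3.6). Either way (3.8) follows.

Now $|u|\le2r\mu$, $1/r\le\mu$ and $\varepsilon r^2\le C$. The chain and product rules therefore give

$$|D_+^jG|\le CX^{j-1}r^{\kappa-2}\mu^j\qquad(1\le j\le k).$$

Integrate $D_-D_+^kv=D_+^{k-1}G$ along the ray $\xi=t+r$, starting at time $0$. Since $(k-1)(\alpha+1)\ge\kappa$,

$$|D_+^kv(t,r)|\le C\xi^\kappa\mu(\xi)^k+CX^{k-2}\int_r^\infty\rho^{\kappa-2}\mu(\rho)^{k-1}d\rho\le CX^{k-2}r^\kappa\mu(r)^k .$$

By (3.8) for $j<k$, the same bound holds for $D_+^kv-r^\kappa D_+^ku$. Hence $X^{k-1}\le\max(2^{k-1},CX^{k-2})$, and so $X\le C$. ∎

### 3.3. Absence of high frequencies

Fix $b\in\,]0,1[$ and put $R=A^{1/(20n)}$, $\chi_R=\chi(r/R)$. Let $\Psi$ be a complex Schwartz function on $\mathbb R$ whose moments all vanish, and write $\|\Psi\|=\int\langle\sigma\rangle^{60n^2}|\Psi|\,d\sigma$.

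For $b\le\xi\le S-b$ define

$$\ell(f)=\int_{|\sigma|\le\sqrt A}\Psi(\sigma)f\Bigl(\xi+\frac\sigma{\kappa A}\Bigr)d\sigma .$$

For a function $F$ of $(t,r)$, let $J[F]$ be the function $\xi'\mapsto\int_{\xi'}\chi_Rr^\kappa F$.

**Proposition 3.3.** *One has*

$$|\ell(J[g(u)])|\le C\|\Psi\|A^{-3/5}. \tag{3.9}$$

*Moreover, uniformly for $h\in\mathcal H$,*

$$\ell(J[h(u)])=\int_\xi\chi_Rr^\kappa\int_{\mathbb R}\Psi(\sigma)h(u+\sigma z)\,d\sigma+O(\|\Psi\|A^{-3/5}). \tag{3.10}$$

*Proof.* Let $I=[\xi-A^{-1/2},\xi+A^{-1/2}]$. Taylor's formula and the vanishing of the moments give

$$|\ell(f)|\le C\|\Psi\|A^{-k}\|f\|_{C^k(I)}\qquad(0\le k\le20n^2). \tag{3.11}$$

As $D_+v=0$ on the axis, (3.7) yields, for $\xi'\in I$,

$$\varepsilon J[g(u)](\xi')=D_+v(0,\xi')+\int_{\xi'}(1-\chi_R)G-\kappa(\kappa-1)\int_{\xi'}\chi_Rr^{\kappa-2}(AV+w). \tag{3.12}$$

We apply $\ell$ to each term. For $f$ vanishing on the axis,

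$$\frac d{d\xi}\int_\xi f=f(0,\xi)+\int_\xi\partial_tf=\frac12f(0,\xi)+\frac12\int_\xi D_+f. \tag{3.13}$$

The first equality also holds when the integral starts at a fixed positive radius.

$1^\circ$ *The data and the region $r\ge R$.* Here $\mu\le A/R$ and $|u|\le2A$. Use the second form of (3.13) repeatedly, with Lemma 3.2, (3.6) and $S\le CA$. It follows that the first two terms on the right of (3.12) have $C^k(I)$-norm at most $CA^{\kappa+1}(A/R)^k$. With $k=20n^2$, their contribution is at most

$$C\|\Psi\|A^{\kappa+1-n}\le C\|\Psi\|A^{-2}.$$

$2^\circ$ *The term with $w$.* By (3.3) its $C^1(I)$-norm is at most $C\varepsilon R^{\kappa+1}$. It contributes at most $C\|\Psi\|\varepsilon A^{-1}R^{\kappa+1}$.

$3^\circ$ *The term with $V$.* By (2.4), $\kappa-2-\alpha\ge2$. The part $r\le1/A$ is therefore bounded by $CA^{-2}$. By (3.4) and the first form of (3.13), the part $r\ge1/A$ has $C^3(I)$-norm at most $CA(\log A+R^\kappa)$. The contribution is at most $C\|\Psi\|A^{-2}R^\kappa$.

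Divide by $\varepsilon\ge A^{-4/3}$ and use $R^{\kappa+2}\le A^{1/20}$. Since $\frac23-\frac1{20}>\frac35$, this proves (3.9).

For (3.10), Lemma 3.1 gives, on the ray $\xi$ and for $|\sigma|\le\sqrt A$,

$$\Bigl|u\Bigl(t+\frac\sigma{\kappa A},r\Bigr)-u(t,r)-\sigma z(t,r)\Bigr|\le CA^{-1}\langle\sigma\rangle^2(r^{-\alpha-2}+r).$$

The resulting error is $O(\|\Psi\|A^{-1}R^{\kappa+2})$. The same bound covers moving the upper limit of the $r$-integral to $\xi$ and extending the $\sigma$-integral to $\mathbb R$. ∎

### 3.4. A bound valid on most rays

Stationary points of $V$ on a ray may be numerous and degenerate. By (3.5), however, $q$ has a non-zero transversal derivative at those where $z\ne0$. This gives the usual square root decay on average.

Put $m=\kappa-2\alpha-2\ge\frac12$ and $\beta=\kappa-\alpha-2$.

**Lemma 3.4.** *Let $\Xi\subset\,]0,S]$ be an interval, and let $\varrho>0$ and $N\ge1$. The following holds for all $\xi$ in a subset of $\Xi$ of measure at least $\frac23|\Xi|$.*

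*Let $F\in C^1(\mathbb R;\mathbb C)$ satisfy $|F|,|F'|\le2$, and let $z_1,K>0$. Let $a$ be a $C^1$ function on the ray with $|a|\le r^\kappa$ and $|a'|\le Kr^\beta$, which vanishes where $r\ge\varrho$ and where $|z|<z_1$. Then*

$$\Bigl|\int_\xi F'(NV)a\Bigr|\le\frac{C_0}{z_1^2}\bigl(1+\varrho^{\alpha+2}+KN^{-1/4}\bigr)\Bigl(1+\frac\varrho{\kappa|\Xi|}\Bigr)\frac{\varrho^m}{m\sqrt N}+C_0K\varrho^{\beta+1}N^{-3/4}.$$

*Proof.* Along the ray,

$$F'(NV)=\frac{F'(NV)}{1+Nq^2}+\frac q{\kappa(1+Nq^2)}\frac d{dr}F(NV).$$

We integrate by parts. There are no boundary terms, since $a\to0$ at the axis and $z=0$ at $t=0$. We also have $|q'|\le C_0\kappa r^{-\alpha-2}$ and

$$\frac{|q|}{1+Nq^2}\le\frac{N^{-1/4}}{1+Nq^2}+N^{-3/4}.$$

It follows that

$$\Bigl|\int_\xi F'(NV)a\Bigr|\le\frac{C_0}{z_1^2}\bigl(1+\varrho^{\alpha+2}+KN^{-1/4}\bigr)\mathcal M(\xi)+C_0K\varrho^{\beta+1}N^{-3/4},$$

where

$$\mathcal M(\xi)=\int_\xi\frac{1_{\{r<\varrho\}}\,z^2r^\beta}{1+Nq^2}.$$

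By (3.5),

$$\frac{z^2r^\beta}{1+Nq^2}=-\frac{zr^{\beta+1}}{2\kappa\sqrt N}D_+\arctan(\sqrt Nq)-\frac{zqr^\beta}{1+Nq^2}.$$

The last term is at most $C_0N^{-1/2}r^{m-1}$ in modulus. Moreover, (3.4) gives $|zr^{\beta+1}|\le C_0r^m$ and $|D_+(zr^{\beta+1})|\le C_0\kappa r^{m-1}$.

Integrate by parts over $\{\xi\in\Xi,\ 0<r<\min(\xi,\varrho)\}$, noting that $D_+=2\partial_\xi+\partial_r$ in these coordinates. The boundary terms vanish at $r=0$ and at $r=\xi$. We obtain

$$\int_\Xi\mathcal M\,d\xi\le\frac{C_0\varrho^m}{m\sqrt N}\Bigl(|\Xi|+\frac\varrho\kappa\Bigr).$$

Chebyshev's inequality completes the proof. ∎

## 4. The Sine-Gordon Equation

In this section $\alpha=\kappa/4$. The difficulty is that different stationary points on one ray might cancel each other. In high dimensions this can be excluded, because the profile is nearly explicit close to the maximum point.

### 4.1. The profile in high dimensions

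Let $\omega=\sqrt7/4$.

**Lemma 4.1.** *Given a compact set in $\mathbb R^2$ and $\delta>0$, the following holds for all sufficiently large $n$. Let $V$ be a profile in $\mathcal D_S$ with $|V(t_0,1)|\ge\frac12$, where $0\le t_0\le S-2$. Then*

$$Z(\tau,y)=V(t_0+\tau/\kappa,\,1+y/\kappa)$$

*is within $\delta$, in the $C^2$-norm on the compact set, of a function*

$$Z_0=a_0e^{-y/4}\cos(\omega\tau+\vartheta),\qquad\tfrac12\le a_0\le3,\quad\vartheta\in\mathbb R. \tag{4.1}$$

*Proof.* Consider a sequence of counterexamples with $\kappa\to\infty$. The functions $Z$ are defined for $|\tau|+|y|<\kappa$ and solve

$$Z_{\tau\tau}=Z_{yy}+2(1+y/\kappa)^{-1}Z_y .$$

By (3.4), a subsequence converges in $C^2_{\rm loc}(\mathbb R^2)$ to $e^{-y/4}W$, where $|W|\le3$, $|W(0,0)|\ge\frac12$ and

$$W_{\tau\tau}=W_{yy}+\tfrac32W_y-\tfrac7{16}W .$$

The symbol of this equation vanishes only at the real frequencies $(\pm\omega,0)$. So the Fourier transform of $W$ is supported at these two points. Being real and bounded, $W$ equals $a_0\cos(\omega\tau+\vartheta)$ with $\frac12\le a_0\le3$. This is a contradiction. ∎

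### 4.2. Proof of Proposition 2.3 in case (I)

Suppose $\Lambda(\sin,T')\le2\Lambda$, so that Section 3 applies. Since $|u(t_0,1)|=A$, we have $|V(t_0,1)|\ge\frac12$.

In the variables of Lemma 4.1, $z=Z_\tau$ and $q=Z_y-Z_\tau$. By (3.4), $|z|\ge\frac1{20}$ implies $y\le Y_0$ for an absolute constant $Y_0>0$. We shall choose first an absolute constant $Y\ge Y_0+3$, then $n_0$, and finally $\lambda_0$. Let $Z_0$ approximate $Z$ on the square $|\tau|,|y|\le2Y+12$.

$1^\circ$ *Choice of rays.* For $Z_0$, the quantities $z$ and $q$ are

$$-a_0\omega e^{-y/4}\sin(\omega\tau+\vartheta)\quad\text{and}\quad\frac{a_0}{\sqrt2}e^{-y/4}\sin(\omega\tau+\vartheta-\gamma),$$

where $\gamma=\arcsin8^{-1/2}$. Put $P=\pi/\omega\in\,]4.7,4.8[$ and $z_0=a_0\omega/\sqrt8\in[\frac1{10},1]$. Choose $\tau_1\in[Y+1,Y+1+2P]$ with $\omega\tau_1+\vartheta\equiv\gamma+\pi$ modulo $2\pi$.

Consider the rays

$$\tau+y=\tau_1+\zeta,\qquad|\zeta|\le\tfrac12 .$$

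They form an interval $\Xi$ of length $1/\kappa$, contained in $[1,S-\frac12]$ for large $n$. Their pieces $|y|\le Y$ lie in the square and in $t>0$. On such a ray the model $q$ has only the simple zeros $y=\zeta+jP$, $j\in\mathbb Z$. At these points

$$z/z_0=(-1)^je^{-(\zeta+jP)/4}.$$

Thus $\bigl|\log|z/z_0|\bigr|$ is at most $\frac18$ for $j=0$, and exceeds $1$ for $j\ne0$.

Fix $\Phi\in C_0^\infty(]\frac12,2[)$ with $0\le\Phi\le1$ and $\Phi=1$ on $[\frac34,\frac43]$. Take $\delta=\delta(Y)$ small and $n_0$ accordingly large. The following then holds for $Z$ itself on the piece $|y|\le Y$, uniformly in $\xi\in\Xi$:

- $q$ is bounded away from zero on the support of $\Phi(-z/z_0)$.
- On the support of $\Phi(z/z_0)$, the function $q$ has exactly one zero $y_*$, and it is bounded away from zero outside a fixed small neighbourhood of $y_*$.
- $|y_*|\le1$ and $\Phi(z/z_0)=1$ at $y_*$. In that neighbourhood, $|dq/dy|$ lies between two positive absolute constants.

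$2^\circ$ *The upper bound.* Choose $\Psi$ with $\int\Psi(\sigma)e^{i\sigma z}d\sigma=\Phi(z/z_0)$. All its moments vanish, and $\|\Psi\|\le C$. Put

$$I_\pm=\int_\xi e^{\pm iu}\,\Phi(\pm z/z_0)\,r^\kappa .$$

We have $\chi_R=1$ on the supports of the integrands, and $\sin\in\mathcal H$. So (3.9) and (3.10) give

$$|I_+-I_-|\le CA^{-3/5}\qquad(\xi\in\Xi). \tag{4.2}$$

$3^\circ$ *The lower bound.* Let $\theta(y)\in[0,1]$ be smooth, with $\theta=0$ for $y\le-Y$ and $\theta=1$ for $y\ge1-Y$. Inserting $\theta$ and $1-\theta$ splits $I_\pm$ as $I_\pm^{\rm out}+I_\pm^{\rm in}$.

In $I_\pm^{\rm out}$ the phase is $\pm AZ$, with $Z$ bounded in $C^3$. The factor $e^{\pm iw}$ is part of the amplitude, whose $C^1$-norm is at most $C$ by (3.3). One integration by parts gives $I_-^{\rm out}=O(A^{-1})$, and stationary phase gives

$$|I_+^{\rm out}|=\frac1\kappa\Bigl(\frac{2\pi}{A\,|\frac{dq}{dy}(y_*)|}\Bigr)^{1/2}\Bigl(1+\frac{y_*}\kappa\Bigr)^\kappa+O(A^{-1}\log A).$$

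The available smoothness suffices here. The Morse substitution is $C^2$, so the amplitude remains $C^1$. One subtracts its value at the stationary point times a cut-off function, and integrates by parts outside an $A^{-1/2}$-neighbourhood.

Hence there is an absolute constant $c_0>0$, independent of $Y$, such that for large $A$

$$|I_+^{\rm out}-I_-^{\rm out}|\ge2c_0\kappa^{-1}A^{-1/2}\qquad(\xi\in\Xi). \tag{4.3}$$

To $I_\pm^{\rm in}$ we apply Lemma 3.4 with

$$N=A,\qquad F(s)=\mp ie^{\pm is},\qquad a=e^{\pm iw}\Phi(\pm z/z_0)(1-\theta)r^\kappa,$$

and with $z_1=\frac1{20}$, $\varrho=1-(Y-1)/\kappa$, $K\le C$. Here $m=\frac\kappa2-2\ge\frac\kappa4$, so $\varrho^m\le e^{-(Y-1)/4}$. For large $A$ there is therefore $\xi\in\Xi$ with

$$|I_+^{\rm in}|+|I_-^{\rm in}|\le C_0e^{-Y/4}\kappa^{-1}A^{-1/2}.$$

Choose $Y$ so that $C_0e^{-Y/4}\le c_0$. On this ray, (4.3) gives $|I_+-I_-|\ge c_0\kappa^{-1}A^{-1/2}$. For large $\lambda$ this contradicts (4.2). Case (I), and with it Theorem 2.1, is proved. ∎

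## 5. Dimensions Twelve and Higher

Now $n\ge12$ and $\alpha=\frac32$. The profiles are no longer explicit. We show that they still have stationary points, and then exclude cancellation by a positivity argument.

### 5.1. Existence of stationary points

**Lemma 5.1.** *There are $L\ge1$ and $b\in\,]0,1[$, depending only on $n$, with the following property. Let $V$ be a profile in $\mathcal D_S$ with $|V(t_0,1)|\ge\frac12$, where $0\le t_0\le S-L$. Then there are an interval $\Xi\subset[b,S-b]$ of length $b$ and a $C^1$ curve $(Q_\xi)_{\xi\in\Xi}$, with $Q_\xi$ on the ray $\xi$, along which*

$$q=0,\qquad\min(t,r,|V|,|z|)\ge b .$$

*Proof.* Consider counterexamples with $L\to\infty$ and $b\to0$, translated so that $t_0$ becomes $0$. By (3.4), a subsequence converges in $C^2_{\rm loc}(\{r>0\})$ to a free wave $V$ with $V(0,1)\ne0$. We may assume that $-t_0\to t_-\in[-\infty,0]$. If $t_-$ is finite, then $\partial_tV=0$ for $t=t_-$.

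Put $\Pi=\{t>t_-,\ r>0\}$. It suffices to find a point of $\Pi$ where $q=0$ while $z$, $q'$ and $V$ are all non-zero. Indeed, the implicit function theorem then gives curves with uniform constants for the approximating profiles, which is a contradiction.

$1^\circ$ *The set $\Gamma=\{q=0,\ z\ne0\}\cap\Pi$ is non-empty.* Suppose it is empty. Then $\nabla V=0$ wherever $q=0$ in $\Pi$. Since $V$ is not constant in $\Pi$, we may assume, after changing its sign, that $\Omega=\{D_-V>0\}\cap\Pi$ is non-empty.

As $\nabla V$ vanishes on $\partial\Omega\cap\Pi$, the field $1_\Omega\nabla V$ is locally Lipschitz, with derivative $1_\Omega\nabla^2V$ almost everywhere. It is therefore the gradient of a $C^{1,1}_{\rm loc}$ solution $W$ of the radial wave equation in $\Pi$. These bounds hold up to $t=t_-$ if $t_-$ is finite. Since $|\nabla W|\le Cr^{-5/2}$, we can normalise $W$ so that $|W|\le Cr^{-3/2}$.

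We have $D_-W\ge0$. If $t_-=-\infty$, integration along incoming characteristics from infinity gives $W\ge0$. If $t_-$ is finite, then on $t=t_-$ we have $W_t=0$, hence $W_r\le0$ and $W\ge0$. So again $W\ge0$ in $\Pi$.

Take $\chi\geq0$, and for small $\delta>0$ let $E(r)=\int_{t_-}^\infty W(t,r)\chi(\delta t)\,dt$. Then

$$(r^{2\kappa}E')'=\delta^2r^{2\kappa}\int_{t_-}^\infty W\chi''(\delta t)\,dt=O(\delta r^{2\kappa-3/2}).$$

Since $r^{2\kappa}E'\to0$ as $r\to0$, we get $E'=O(\delta r^{-1/2})$. Also $E(1/\delta)=O(\delta^{1/2})$. Hence $E(r)=O(\delta^{1/2})$ for each fixed $r$. Letting $\delta\to0$ gives $W=0$, although $\Omega\ne\emptyset$.

$2^\circ$ *Non-degeneracy.* By (3.5), $D_+q\ne0$ on $\Gamma$, so $\Gamma$ is a $C^1$ curve. Suppose that $q'=0$ on all of $\Gamma$. Then $\Gamma$ is locally a segment of an incoming characteristic, and (2.3) shows that $r^\kappa z$ is a non-zero constant on it. The segment therefore continues within $\Gamma$ all the way to the axis. This contradicts $|z|\le Cr^{-5/2}$.

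So $q'\ne0$ somewhere on $\Gamma$. Near that point $\Gamma$ is parametrised by $\xi=t+r$, and $dV/d\xi=\kappa z\ne0$ along it. Hence $V\ne0$ at nearby points of $\Gamma$. ∎

### 5.2. Proof of Proposition 2.3 in case (II)

Put $\delta=A^{-1/20}$, and suppose that

$$\Lambda(g+\delta h,T')\le2\Lambda\quad\text{for all }h\in\mathcal H .$$

Then Section 3 applies to all the corresponding solutions, with the same $A$ and $r_0$. Let $u=AV+w$ be the one with $h=0$. Take $\Xi$ and $Q_\xi$ from Lemma 5.1, and put $c(\xi)=AV(Q_\xi)$. Then $|c(\xi)|\ge bA$ and $|dc/d\xi|\ge bA$.

$1^\circ$ *Thin level sets.* In the original variables, let $\mathcal C=\mathcal D_{T'}\cap\{t\ge0\}$ and

$$M(c)=\iint_{\mathcal C}\langle u_g-c\rangle^{-n-1}dx\,dt .$$

In $\mathcal C$, the inequality $|u_g|\ge bA/2$ implies $|x|\le Cr_0$. As $r_0\ge1/A$,

$$\int_{|c|\ge bA}M(c)\,dc\le Cr_0^n+CA^{-n}\le Cr_0^n .$$

Consequently, on a subset of $\Xi$ of measure at least $\frac23|\Xi|$,

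$$M(c(\xi))\le Cr_0^n/A. \tag{5.1}$$

Let $\xi$ be such a point and write $c=c(\xi)$.

$2^\circ$ *Comparison of solutions.* Let $h_*$ be a real even Schwartz function such that $0\le\hat h_*\le1$, $\operatorname{supp}\hat h_*\subset[-1,1]$, and $\hat h_*=1$ on $[-\frac12,\frac12]$. Here $\hat h(\nu)=\int h(s)e^{-is\nu}ds$. Then $|h_*^{(k)}|\le1/\pi$ for all $k\ge0$. So for each $y\in\mathbb R$,

$$h=h_*(\cdot-c-y)-h_*(-c-y)\in\mathcal H .$$

Put $\tilde g=g+\delta h$ and $\frac1p=\frac12+\frac1{4n}$. We have

$$|h(s)|\le C\langle y\rangle^{n+1}\bigl(\langle s-c\rangle^{-n-1}+A^{-n-1}\bigr),$$

so (5.1) gives

$$\|h(u_g)\|_{L^p(\mathcal C)}\le C\langle y\rangle^{n+1}(r_0^n/A)^{1/p}.$$

Let $f$ solve $\Box f=-1_{\mathcal C}\bigl(\tilde g(u_{\tilde g})-g(u_g)\bigr)$ with zero data. By finite propagation speed, $f=u_{\tilde g}-u_g$ in $\mathcal C$. Hence

$$|\Box f|\le C|f|+\delta1_{\mathcal C}|h(u_g)| .$$

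The energy estimate, the embedding $L^p\subset H^{-1/4}$ and Gronwall's inequality give

$$\sup_{0\le t\le T'}\|f(t)\|_{H^{3/4}}\le C\delta\|h(u_g)\|_{L^p(\mathcal C)} .$$

Radial functions satisfy $|x|^{n/2-s}|f(x)|\le C\|f\|_{H^s}$ for $\frac12<s<\frac n2$; see [CO]. Write $\tilde u$ for the rescaled $u_{\tilde g}$. In the rescaled variables, the powers of $r_0$ combine to the bounded factor $r_0$, and we obtain

$$|\tilde u-u|\le C\delta\langle y\rangle^{n+1}A^{-\frac12-\frac1{4n}}r^{\frac14-\kappa}\quad\text{in }\mathcal D_S\cap\{t\ge0\}. \tag{5.2}$$

Now write

$$\delta h(u)=\tilde g(\tilde u)-g(u)-\bigl(\tilde g(\tilde u)-\tilde g(u)\bigr).$$

Apply (3.9) to the first two terms and (5.2) to the third. This gives

$$|\ell(J[h(u)])|\le C\|\Psi\|\Bigl(\delta^{-1}A^{-3/5}+\langle y\rangle^{n+1}A^{-\frac12-\frac1{4n}}R^{5/4}\Bigr).$$

By (3.10) and $\int\Psi=0$, it follows that

$$\Bigl|\int_\xi\chi_Rr^\kappa\int\Psi(\sigma)h_*(u-c-y+\sigma z)\,d\sigma\Bigr|\le C\|\Psi\|\langle y\rangle^{n+1}A^{-\frac12-\frac1{8n}}. \tag{5.3}$$

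This holds for every $y$ and every $\Psi$ with vanishing moments.

$3^\circ$ *Superposition.* By Lemma 5.1 and (3.4), the values $z(Q_\xi)$ lie in a fixed compact subset of $\mathbb R\setminus\{0\}$. Fix $\Phi\in C_0^\infty(\mathbb R\setminus\{0\})$ with $0\le\Phi\le1$ and $\Phi=1$ near this set.

Fix also an everywhere positive Schwartz function $\psi$ with $\operatorname{supp}\hat\psi\subset[-\frac12,\frac12]$. One may take a Gaussian convolved with the square of a suitable band-limited function. For $B\ge1$ define $\psi_B$ by $\hat\psi_B(\nu)=\hat\psi(\nu)\hat h_*(B\nu)$. Then

$$|\psi_B(s)|\le CB^{-1}(1+s^2/B^2)^{-1}. \tag{5.4}$$

Here and below, only the constants written $C_B$ depend on $B$. Set

$$\Theta(\sigma,y)=(2\pi)^{-2}\iint(\hat\psi-\hat\psi_B)(\nu)\,\Phi(\zeta/\nu)\,e^{i\nu y-i\zeta\sigma}\,d\nu\,d\zeta .$$

The symbol is smooth and compactly supported away from both axes. So $\Theta$ is a Schwartz function whose moments in $\sigma$ all vanish. Moreover,

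$$\Theta(\sigma,\cdot)*h_*=\Theta(\sigma,\cdot),\qquad\int\Theta(\sigma,s+\sigma z)\,d\sigma=(\psi-\psi_B)(s)\,\Phi(z).$$

Take $\Psi=\Theta(\cdot,y)$ in (5.3) and integrate in $y$. By (3.4), $\Phi(z)$ vanishes for $r\ge\varrho$, where $\varrho$ is a constant. Thus $\chi_R$ may be omitted, and

$$\Bigl|\int_\xi(\psi-\psi_B)(u-c)\,\Phi(z)\,r^\kappa\Bigr|\le C_BA^{-\frac12-\frac1{8n}}. \tag{5.5}$$

$4^\circ$ *Positivity.* At $Q_\xi$ we have $AV=c$ and $V'=0$. Within distance $A^{-1/2}$ of $Q_\xi$ on the ray, it follows that $|u-c|\le C$ and $\Phi(z)=1$. Since $\psi>0$ and $\Phi\ge0$,

$$\int_\xi\psi(u-c)\,\Phi(z)\,r^\kappa\ge c_1A^{-1/2}, \tag{5.6}$$

with $c_1>0$ independent of $A$ and $B$.

Choose $\xi$ so that both (5.1) and Lemma 3.4 with $N=A/B$ hold. This is possible because each holds on two thirds of $\Xi$. Use that lemma with $F(s)=\arctan(s-c/B)$ and $a=\Phi(z)r^\kappa$. By (5.4) and $|w|\le C$,

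$$\int_\xi|\psi_B(u-c)|\,\Phi(z)\,r^\kappa\le\frac CB\int_\xi F'(NV)a\le CB^{-1/2}A^{-1/2}. \tag{5.7}$$

Fix $B$ so that $CB^{-1/2}\le c_1/2$. Then (5.6) and (5.7) contradict (5.5) for large $\lambda$. This proves case (II), and Theorem 2.2. ∎

## 6. Final Remarks

**Remark 6.1** (The singularity). The solutions in both theorems remain bounded in $H^2$ up to $T_{\max}$, and they satisfy $|u|\le C_\varphi\lambda|x|^{1-n/2}$. They therefore become unbounded only near $x=0$, and they continue globally as $H^2$ solutions.

**Remark 6.2** (The dimension $n_0$). Lemma 4.1 is proved by compactness, so no numerical value of $n_0$ is obtained. Section 3 and Lemma 5.1 apply to $g=\sin$ for every $n\ge12$. What is missing for $12\le n<n_0$ is a proof that the stationary points on a ray cannot cancel.

**Remark 6.3** (Comparison with systems). Tao's systems blow up already for $n=11$, and Theorem 2.2 does not reach that dimension. A non-degenerate stationary point costs the factor $A^{-1/2}$. This factor turns his condition $\frac{n+1}2\ge3+\sqrt8$ into the condition $\frac n2>3+\sqrt8$ arising from (2.1).
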